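\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{step}{Step}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\gen}{{\overline\eta}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PsAut}{PsAut}
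\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\vol}{vol}

\title[Cones and birational automorphisms in Calabi--Yau families]{Generic constancy of movable cones and birational automorphism groups in families of Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in a family of complex klt Calabi--Yau pairs with $H^1(\cO)=H^2(\cO)=0$, the pseudo-effective cone, the movable cone and the group of pseudo-automorphisms are constant over a dense Zariski open subset of the base. The dimension is arbitrary, and neither the Morrison--Kawamata cone conjecture nor any form of abundance is assumed. It follows that only finitely many such cones and groups occur in a given family, and that the movable cone conjecture for these pairs reduces to pairs defined over $\overline{\QQ}$. For Calabi--Yau threefolds we obtain the same result for nef cones and automorphism groups. The case of nef cones in general is left open.
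\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section:intro}

\subsection{Cones of divisors in families}
Let $f:\cX\to T$ be a family of complex projective varieties. By semicontinuity, the cones of divisors of the fibers $X_t$ are constant outside a countable union of proper closed subsets of $T$. This union can be dense even when the Picard number is constant. It happens for blow-ups of $\mathbb P^2$ (Example~\ref{eg:lc}), where Lesieutre~\cite{Les14} showed that even a single $\mathbb R$-divisor can lose its nefness on a dense set of fibers. One therefore asks for which families the cones are \emph{generically constant}, that is, constant over a dense Zariski open subset.

For families of Fano type the answer is affirmative; see de Fernex and Hacon~\cite{dFH11} and Choi, Li and Zhou~\cite{CLZ25}. The cones are then rational polyhedral, so only finitely many divisors have to be followed.

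The cones of a Calabi--Yau variety can have infinitely many extremal rays. Wilson~\cite{Wil92} proved that the nef cone of a smooth Calabi--Yau threefold jumps only in the presence of surfaces ruled over elliptic curves. Divisors that do not deform, and the reflections attached to them, were studied further by Gross~\cite{Gro97}, Markman~\cite{Mar10} and Lutz~\cite{Lut24}. In arbitrary dimension, Choi, Li, Li and Zhou~\cite{CLLZ25} established generic constancy for varieties that satisfy an axiomatic form of the Morrison--Kawamata cone conjecture, which reduces the problem to finitely many divisors modulo a group action. To our knowledge, no unconditional result has been available in arbitrary dimension.

In this paper, we solve the problem unconditionally for pseudo-effective cones and movable cones, and we show that the birational automorphism group is generically constant as well. The statements in this section are for smooth varieties. In the body of the paper they are proved for $\QQ$-factorial klt pairs.

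\begin{thm}[\textup{Special case of Theorem~\ref{thm:main}}]\label{thm:main-intro}
Let $f:\cX\to T$ be a smooth projective morphism of complex varieties whose fibers $X_t$ are connected and satisfy
$$
K_{X_t}\sim_{\QQ}0\quad\text{and}\quad H^1(X_t,\cO_{X_t})=H^2(X_t,\cO_{X_t})=0.
$$
Let $X_\gen$ be the geometric generic fiber. Then there exists a dense Zariski open subset $U\subseteq T$ such that, for every closed point $t\in U$, specialization gives an isomorphism $\Pic(X_\gen)\cong\Pic(X_t)$ with the following properties:
\begin{enumerate}[$(1)$]
\item It preserves $h^0$ of every big line bundle.
\item It identifies $\Eff(X_\gen)$ with $\Eff(X_t)$ and $\Mov(X_\gen)$ with $\Mov(X_t)$.
\item It is equivariant for a group isomorphism $\Bir(X_\gen)\cong\Bir(X_t)$.
\end{enumerate}
\end{thm}

The version for pairs covers, in particular, all $\QQ$-factorial klt Calabi--Yau pairs on rationally connected varieties. In general one cannot take $U=T$ (Example~\ref{eg:F2}), replace klt by log canonical (Example~\ref{eg:lc}), or drop the vanishing of $H^2(\cO)$ (Example~\ref{eg:K3}).

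In dimension three we also control the nef cone.

\begin{thm}[\textup{Special case of Theorem~\ref{thm:threefold}}]\label{thm:threefold-intro}
In Theorem~\ref{thm:main-intro}, suppose that $\dim X_t=3$ and $K_{X_t}\sim0$. Then $U$ can be chosen so that $\Nef(X_\gen)=\Nef(X_t)$ and $\Aut(X_\gen)\cong\Aut(X_t)$ for every closed point $t\in U$.
\end{thm}

For smooth threefolds this is close to the work of Wilson, Szendr\H{o}i and Lutz \cite{Wil92,Sze99,Lut24}. Theorem~\ref{thm:threefold} allows canonical singularities.

\subsection{Applications}
Since $U$ is open, Noetherian induction applies.

\begin{cor}[\textup{Special case of Corollary~\ref{cor:finite}}]
Let $f$ be as in Theorem~\ref{thm:main-intro}. As $t$ runs over all closed points of $T$, there are only finitely many isomorphism classes of the data
$$
\big(\Pic(X_t),\ \Eff(X_t),\ \Mov(X_t),\ \Bir(X_t)\big).
$$
\end{cor}

A dense open subset of a variety over $\overline{\QQ}$ contains $\overline{\QQ}$-points, whereas a very general locus need not. This gives the following reduction.

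\begin{cor}[\textup{Special case of Corollary~\ref{cor:Qbar}}]
If the movable cone conjecture holds for the $n$-dimensional Calabi--Yau manifolds with $H^1(\cO)=H^2(\cO)=0$ that are defined over $\overline{\QQ}$, then it holds for all such manifolds over $\CC$.
\end{cor}

The form of the conjecture that we use is recalled before Corollary~\ref{cor:Qbar}.

\subsection{Questions}
The following two cases are not settled here.

\begin{ques}
In the situation of Theorem~\ref{thm:main}, is the nef cone generically constant?
\end{ques}

What remains is to control flops of a special fiber that disappear on the generic fiber, such as Mukai flops.

\begin{ques}
Suppose that $H^1(\cO)$ or $H^2(\cO)$ does not vanish. Are the intersections of $\Eff(X_t)$ and $\Mov(X_t)$ with $N^1(X_\gen)$ generically constant?
\end{ques}

\subsection{A finiteness theorem}
The cone conjecture is replaced by the following statement about a single variety.

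\begin{thm}[\textup{Special case of Theorem~\ref{thm:finite}}]\label{thm:finite-intro}
Let $X$ be a smooth complex projective variety of dimension $n$ with $K_X\sim_{\QQ}0$ and $H^1(X,\cO_X)=0$, and fix $d>0$. Up to isomorphism, there are only finitely many pairs $(Z,L)$ such that $Z$ is a small modification of $X$ and $L$ is a very ample line bundle on $Z$ with $L^n\le d$.
\end{thm}

The idea of deducing such a statement from the period map is due to Szendr\H{o}i~\cite{Sze99}, who treated threefolds; see also \cite{BFMT25} for period maps of Calabi--Yau pairs. Our proof combines the theorem of Cattani, Deligne and Kaplan~\cite{CDK95} with Ambro's theorem~\cite{Amb05} that a family with flat Hodge line bundle splits after a base change.

Let us explain how it is used. Fix a polarization $H$ of the family. The generic fiber has finitely many polarized models of degree at most that of $H$, so we can remove from $T$ the points where one of them becomes isomorphic to $(X_t,H_t)$ in a new way. Over the remaining points, an isomorphism between the special fibers of two birational models of the family extends to the families (Proposition~\ref{prop:rigid}). Now suppose that the movable cone jumps at $t$. The jump is realized by a flop of the total space that modifies a divisor of $X_t$. After further flops the special fiber is $X_t$ again, so we get a birational automorphism of the family that specializes to the identity. It fixes a big class, so it has finite order, and therefore it is trivial. This shows that there was no jump.

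This paper is organized as follows. Section~\ref{section:notation} fixes notation and contains basic lemmas. In Section~\ref{section:finite} we prove Theorem~\ref{thm:finite-intro}. Section~\ref{section:models} studies birational models of a family over a curve. In Section~\ref{section:main} we prove the main theorems and their corollaries. Section~\ref{section:examples} contains the examples.

\section{Notation and terminology}\label{section:notation}

We work over $\CC$, although geometric fibers may be defined over other algebraically closed fields of characteristic zero. We follow \cite{KM98} for singularities of pairs. Boundaries are effective $\QQ$-divisors.

\begin{defn}
A \emph{Calabi--Yau pair} is a projective klt pair $(X,\Delta)$ with $K_X+\Delta\sim_{\QQ}0$. In this paper, we call it \emph{strict} if $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. It is \emph{terminal} if every exceptional divisor over $X$ has positive discrepancy with respect to $(X,\Delta)$.
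\end{defn}

Klt singularities are rational, so strictness is a birational invariant. If $(X,\Delta)$ is strict and $\QQ$-factorial, then $\Cl(X)$ is finitely generated and $\Cl(X)\otimes\mathbb R=N^1(X)$. A $\QQ$-divisor is \emph{movable} if its stable base locus has codimension at least two. The closed cones in $N^1(X)$ spanned by the effective and the movable divisors are denoted by $\Eff(X)$ and $\Mov(X)$.

A birational map of normal varieties is \emph{small} if it is an isomorphism in codimension one. A \emph{small modification} of $(X,\Delta)$ is a projective pair $(Z,\Gamma)$ with a small map $X\dashrightarrow Z$ taking $\Delta$ to $\Gamma$. It is crepant, and $(Z,\Gamma)$ is again a Calabi--Yau pair. The group of small self-maps of $X$ preserving $\Delta$ is denoted by $\PsAut(X,\Delta)$.

We use the following results of \cite[Corollaries~1.4.2 and~1.4.3]{BCHM}, together with the base point free theorem. Let $(\cY,\Delta)$ be a klt pair, projective over a quasi-projective variety $C$, with $K_\cY+\Delta\sim_{\QQ}0$.
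\begin{itemize}
\item If $\cY$ is $\QQ$-factorial and a $\QQ$-divisor $D$ is big over $C$, then a $D$-MMP over $C$ with ample scaling terminates with a model on which $D$ is semi-ample over $C$. Indeed, we may assume $D\ge0$, and then it is a $(K_\cY+\Delta+\varepsilon D)$-MMP.
\item Any finite set of exceptional divisors over $\cY$ with discrepancy at most zero is the set of exceptional divisors of a projective birational morphism from a $\QQ$-factorial variety. In particular, $\QQ$-factorial terminalizations exist.
\end{itemize}

\begin{lem}\label{lem:terminal}
Let $\varphi:(X,\Delta)\dashrightarrow(Z,\Gamma)$ be a crepant birational map of Calabi--Yau pairs. If $(X,\Delta)$ is terminal, then $\varphi^{-1}$ contracts no divisor.
\end{lem}

\begin{proof}
A prime divisor on $Z$ has discrepancy at most zero with respect to $(Z,\Gamma)$, hence with respect to $(X,\Delta)$. So it is not exceptional over $X$.
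\end{proof}

In particular, $\Bir(X)=\PsAut(X,0)$ if $X$ is smooth and $K_X\sim_{\QQ}0$.

\begin{lem}\label{lem:aut}
Let $(Z,\Gamma)$ be a Calabi--Yau pair and let $L$ be an ample line bundle. Then the group $\Aut(Z,\Gamma,L)$ of automorphisms preserving $\Gamma$ and the isomorphism class of $L$ is finite.
\end{lem}

\begin{proof}
It is a linear algebraic group, while $\Aut^0(Z,\Gamma)$ is an abelian variety by \cite[Proposition~4.6]{Amb05}.
\end{proof}

\begin{lem}\label{lem:field}
Let $(X,\Delta)$ be a $\QQ$-factorial strict Calabi--Yau pair over an algebraically closed field $K$, and let $\Omega\supseteq K$ be algebraically closed. Then extension of scalars to $\Omega$ does not change $\Cl$, the function $h^0$ on it, the set of movable classes, the nef cone, or $\PsAut$. Every polarized small modification of $(X,\Delta)_\Omega$ is defined over $K$.
\end{lem}

\begin{proof}
The Picard scheme of a resolution of $X$ is discrete, so $\Cl$ is unchanged. Sections, base loci and ampleness are compatible with field extensions. A polarized small modification is the $\mathrm{Proj}$ of the section ring of an element of $\Cl(X_\Omega)=\Cl(X)$, so it is defined over $K$. Fix an ample line bundle $H$ on $X$. An element $g\in\PsAut(X_\Omega,\Delta_\Omega)$ is an isomorphism from the polarized small modification defined by $g^*H$ to $(X,\Delta,H)_\Omega$. The scheme of such isomorphisms is finite over $K$ by Lemma~\ref{lem:aut}, so $g$ is defined over $K$.
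\end{proof}

Let $(C,0)$ be a pointed smooth affine curve. We freely replace $C$ by a neighborhood of $0$. By a \emph{finite base change} we mean the base change along a non-constant morphism $(C',0)\to(C,0)$ of such curves.

\begin{defn}
A \emph{Calabi--Yau family} over $(C,0)$ consists of a surjective projective morphism $\cY\to C$ with connected fibers from a normal variety, and a horizontal boundary $\Delta$, such that $K_\cY+\Delta\sim_{\QQ}0$ and $(\cY,\Delta+Y_0)$ is plt. Here $Y_0$ is the scheme-theoretic fiber over $0$.
\end{defn}

The fiber $Y_0$ is then a normal variety \cite[Proposition~5.51]{KM98}. Hence $\cY$ is smooth at the points of codimension at most one of $Y_0$, and Weil divisor classes restrict to $Y_0$. By adjunction and its inverse \cite[Theorem~5.50]{KM98}, the plt condition amounts to saying that $Y_0$ is normal and $(Y_0,\Delta_0:=\Delta|_{Y_0})$ is klt. Thus Calabi--Yau families are stable under finite base change.

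The next lemma is a standard variant of a theorem of Matsusaka and Mumford~\cite{MM64}.

\begin{lem}\label{lem:MM}
Let $\varphi:(\cY,\Delta)\dashrightarrow(\cY',\Delta')$ be a birational map of Calabi--Yau families over $(C,0)$ that is a small modification on the generic fibers.
\begin{enumerate}[$(1)$]
\item The map $\varphi$ is small, and it induces a crepant birational map $\varphi_0:(Y_0,\Delta_0)\dashrightarrow(Y'_0,\Delta'_0)$.
\item If $L$ and $L'$ are relatively ample line bundles that correspond to each other on the generic fibers, then $\varphi$ is an isomorphism and $\varphi^*L'\cong L$.
\end{enumerate}
\end{lem}

\begin{proof}
On a common resolution, the pullbacks of $K_\cY+\Delta$ and $K_{\cY'}+\Delta'$ differ by a vertical $\QQ$-principal divisor, hence by a multiple of the whole fiber over $0$. Let $A$ and $A'$ be the log discrepancy functions of $(\cY,\Delta+Y_0)$ and $(\cY',\Delta'+Y'_0)$, and let $z$ be a local parameter at $0$. Then $A'(v)=A(v)+c\,v(z)$ for a constant $c$ and all divisorial valuations $v$. Both functions are non-negative, and they vanish only at $\mathrm{ord}_{Y_0}$ and $\mathrm{ord}_{Y_0'}$, respectively. Evaluating at these two valuations gives $c\ge0$ and $c\le0$. So $c=0$ and the two valuations coincide. Thus $\varphi$ is small, and $\varphi_0$ is crepant by adjunction.

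In (2), we have $\varphi^*L'\cong L$ near the fiber over $0$, since this fiber is integral. Hence $\cY$ and $\cY'$ are the $\mathrm{Proj}$ of the same algebra.
\end{proof}

\begin{lem}\label{lem:tame}
Let $g$ be a small self-map over $C$ of a Calabi--Yau family $(\cY,\Delta)$. If $g$ has finite order and $g_0=\mathrm{id}$, then $g=\mathrm{id}$.
\end{lem}

\begin{proof}
The map $g$ acts on the discrete valuation ring $(\cO_{\cY,Y_0},\mathfrak m)$, fixing the uniformizer $z$ and the residue field. So it acts unipotently on each $\cO_{\cY,Y_0}/\mathfrak m^i$. In characteristic zero, a unipotent operator of finite order is the identity.
\end{proof}

\section{Finiteness of polarized models}\label{section:finite}

\subsection{Results from Hodge theory}

\begin{thm}[\textup{\cite[Theorem~1.1]{CDK95}}]\label{thm:CDK}
Let $(\mathbb V,Q)$ be a polarized variation of integral Hodge structure of weight zero on a smooth variety $S$, and fix $c>0$. The space of pairs $(s,u)$, where $u\in\mathbb V_s$ is integral of type $(0,0)$ and $Q(u,u)\le c$, is algebraic and finite over $S$.
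\end{thm}

Let $(Z,\Gamma)$ be a Calabi--Yau pair of dimension $n$. Let $m$ be its \emph{index}, the least positive integer such that $m\Gamma$ is integral and $m(K_Z+\Gamma)\sim0$. There is a rational $m$-canonical form $\phi$ with divisor $-m\Gamma$, unique up to a scalar. Let $V$ be a $\mu_m$-equivariant smooth projective model of the cyclic cover obtained by extracting an $m$-th root $\omega$ of $\phi$. The birational class of $V$ does not change under small modifications of $(Z,\Gamma)$.

Since $(Z,\Gamma)$ is klt, $\omega$ is square integrable, so $\omega\in H^{n,0}(V)$. It spans an eigenspace of $\mu_m$. Indeed, if $a\in\CC(Z)$ and $a\omega$ is square integrable, then $a$ has no poles on $Z$ because $\Gamma\ge0$, so $a$ is constant.

Let $(\cZ,\Gamma)\to S$ be a family of Calabi--Yau pairs of index $m$ with $m(K_{\cZ/S}+\Gamma)\sim0$. After shrinking $S$, the construction above gives a smooth projective morphism $h:\mathcal V\to S$ and a line subbundle $\mathcal L\subseteq R^nh_*\CC\otimes\cO_S$ with fibers $\CC\omega_s$.

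\begin{thm}[\textup{Ambro}]\label{thm:Ambro}
If $\mathcal L$ is spanned by a flat section, then $(\cZ,\Gamma)\times_SS'\cong(Z,\Gamma_Z)\times S'$ over $S'$ for some pair $(Z,\Gamma_Z)$ and some dominant generically finite morphism $S'\to S$.
\end{thm}

\begin{proof}
Compactify the family. After a generically finite base change, its moduli divisor is given by the canonical extension of $\mathcal L$ \cite[Lemma~5.2]{Amb04}, so it is numerically trivial. By \cite[Theorem~3.3]{Amb05}, after a further base change the family is generically the pullback of a family with big moduli divisor along a surjective morphism, and the moduli divisors are compatible with this pullback. Hence the base of the latter family is a point.
\end{proof}

\subsection{The finiteness theorem}

\begin{thm}\label{thm:finite}
Let $(X,\Delta)$ be an $n$-dimensional Calabi--Yau pair with $H^1(X,\cO_X)=0$ over an algebraically closed subfield of $\CC$, and fix $d>0$. Up to isomorphism, there are only finitely many triples $(Z,\Gamma,L)$ such that $(Z,\Gamma)$ is a small modification of $(X,\Delta)$ and $L$ is a very ample line bundle with $L^n\le d$ and $L^{n-1}\cdot\Gamma\le d$.
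\end{thm}

Here the isomorphisms are not required to be compatible with the maps from $X$.

\begin{proof}
Non-isomorphic triples stay non-isomorphic over $\CC$, so we may work over $\CC$. Suppose that there are infinitely many isomorphism classes.

\setcounter{step}{0}
\begin{step}
In this step, we put the triples into a family. The varieties $Z$ and the components of $\Gamma$ have bounded degree in a projective space of bounded dimension, and the coefficients of $\Gamma$ are those of $\Delta$. So all the triples occur as fibers of a family $(\cZ,\Gamma,L)\to S$ with $S$ of finite type. Let $\Sigma\subseteq S$ be the set of the corresponding closed points. Replace $S$ by a closed subset that is minimal among those in which $\Sigma$ represents infinitely many classes. Then $S$ is irreducible, $\Sigma$ is dense, and $\Sigma$ represents infinitely many classes in every dense open subset. These properties survive dominant generically finite base changes.

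Let $m$ be the index of $(X,\Delta)$. Shrink $S$ so that it is smooth, $\cZ\to S$ is flat with normal fibers, and $\cO_\cZ(m(K_{\cZ/S}+\Gamma))$ is flat over $S$ and restricts to $\cO_{Z_s}(m(K_{Z_s}+\Gamma_s))$ on each fiber. This restriction is trivial for $s\in\Sigma$, so the sheaf is invertible after shrinking $S$. Triviality of a line bundle on integral fibers is a closed condition, so we may assume that the sheaf is trivial. Using a simultaneous log resolution and semicontinuity, we may further assume that all the fibers are Calabi--Yau pairs of index $m$ with $H^1(\cO)=0$. We then obtain $h:\mathcal V\to S$ and $\mathcal L$ as above. For $s\in\Sigma$, the fiber $V_s$ is birational to the fixed variety $V$ attached to $(X,\Delta)$.
\end{step}

\begin{step}
In this step, we show that $\mathcal L$ is spanned by a flat section after a base change. For a smooth projective $n$-fold $W$, let $\mathbb T(W)$ be the smallest saturated sub-Hodge structure of $H^n(W,\mathbb Z)/\mathrm{torsion}$ whose complexification contains $H^{n,0}(W)$. It lies in the primitive cohomology for every ample class, so it is polarized by the cup product, up to sign. For a birational morphism $W'\to W$ of smooth projective varieties, the pullback on $H^n/\mathrm{torsion}$ is a split injection of Hodge structures that preserves the cup product and is bijective on $H^{n,0}$. Hence the polarized integral Hodge structure $\mathbb T(W)$ is a birational invariant.

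Put $\mathbb T:=\mathbb T(V)$, and let $\mathbb H$ be the primitive part of $R^nh_*\mathbb Z/\mathrm{torsion}$. For each $s\in\Sigma$ we get an isometric embedding of Hodge structures
$$
u_s:\mathbb T\hookrightarrow\mathbb H_s\quad\text{with}\quad u_s(\mathbb T^{n,0})=H^{n,0}(V_s).
$$
It is an integral class of type $(0,0)$ in the variation $\mathrm{Hom}(\mathbb T,\mathbb H)$. This variation is polarized by a fixed multiple of $(u,v)\mapsto\mathrm{tr}(u^\dagger v)$, where $u^\dagger$ is the adjoint, and $\mathrm{tr}(u_s^\dagger u_s)=\mathrm{rank}\,\mathbb T$ does not depend on $s$.

By Theorem~\ref{thm:CDK}, the points $(s,u_s)$ lie on finitely many varieties finite over $S$. Since $\Sigma$ is dense, one of those containing such a point dominates $S$. After the base change to a dense open subset of it, there is a morphism of variations $u:\mathbb T\to\mathbb H$ from the constant variation, which is an isometric embedding. Comparing dimensions, we get $u(\mathbb T^{n,0})=H^{n,0}(V_s)$ for all $s$. Thus these spaces form a constant sub-local system. The group $\mu_m$ acts on it by flat automorphisms and $\mathcal L$ is an eigenbundle, so $\mathcal L$ is spanned by a flat section.
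\end{step}

By Theorem~\ref{thm:Ambro}, we may now assume that $(\cZ,\Gamma)=(Z,\Gamma_Z)\times S$. Since $H^1(Z,\cO_Z)=0$ and $S$ is connected, the line bundles $L_s$ on $Z$ are all isomorphic. So all the fibers are isomorphic as triples, a contradiction.
\end{proof}

\section{Birational models of a family}\label{section:models}

Throughout this section, $f:\cX\to T$ is a surjective projective morphism of normal varieties with $\dim T>0$, and $\Delta$ is a boundary on $\cX$. We assume that $(X_\gen,\Delta_\gen)$ is a $\QQ$-factorial \emph{terminal} strict Calabi--Yau pair of dimension $n$. From now on, to \emph{shrink} $T$ means to replace it by a variety that is \'etale over it.

\subsection{Choice of the open set}
Put $\Lambda:=\Cl(X_\gen)$ and $N:=\Lambda\otimes\QQ$. After shrinking $T$, we may assume the following.
\begin{enumerate}
\item[(P1)] The variety $T$ is smooth and affine, $f$ is flat, $\Delta$ is horizontal, and $K_\cX+\Delta\sim_{\QQ}0$. Every geometric fiber is a $\QQ$-factorial terminal strict Calabi--Yau pair. The components of $\Delta$ are flat over $T$ and restrict to distinct prime divisors on it.
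\item[(P2)] The group $\Lambda$ is generated by the classes of $\QQ$-Cartier Weil divisors on $\cX$, and restriction identifies it with the class group of every geometric fiber.
\end{enumerate}
To see this, spread out a log resolution of $(X_\gen,\Delta_\gen)$ to a simultaneous log resolution $\mathcal W\to\cX$ whose exceptional divisors restrict to those of each fiber. This gives the assertions on singularities and cohomology. The fibers of $\mathcal W\to T$ are smooth and projective with $H^1(\cO)=H^2(\cO)=0$, so $\Pic_{\mathcal W/T}$ is \'etale over $T$ and satisfies the valuative criterion of properness (see \cite{Kle05}). Its geometric generic fiber is a finitely generated group, so it becomes constant after shrinking $T$. Dividing by the exceptional divisors identifies the class groups of all the fibers with $\Lambda$. Finitely many generators of $\Lambda$ are $\QQ$-Cartier on $\cX$ after shrinking $T$, so all the fibers are $\QQ$-factorial.

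Fix a line bundle $H$ on $\cX$ that is very ample and has no higher cohomology on each fiber. Fix $d$ with $H_t^n\le d$ and $H_t^{n-1}\cdot\Delta_t\le d$.

All these data are defined over a countable algebraically closed field $k\subset\CC$, say $T=T_k\times_k\CC$. We call a geometric point of $T$ \emph{very general} if it lies over the generic point of $T_k$. The fiber over such a point is a base change of $X_K$, where $K:=\overline{k(T_k)}$. By Lemma~\ref{lem:field}, all very general fibers have the same cones and the same group $\PsAut$. This applies in particular to $X_\gen$.

Apply Theorem~\ref{thm:finite} to $(X_K,\Delta_K)$ and $d$, and list the resulting triples that are not isomorphic to $(X_K,\Delta_K,H_K)$. After shrinking $T_k$, they spread out to flat families $(\cZ_i,\Gamma_i,L_i)\to T$, $1\le i\le r$, of polarized Calabi--Yau pairs with $K_{\cZ_i}+\Gamma_i\sim_{\QQ}0$. We may assume the following.
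\begin{enumerate}
\item[(P3)] If $s$ is very general, then every triple as in Theorem~\ref{thm:finite} for $(X_s,\Delta_s)$ and $d$ is isomorphic to the fiber over $s$ of $(\cX,\Delta,H)$ or of some $(\cZ_i,\Gamma_i,L_i)$.
\item[(P4)] For every closed point $t\in T$ and every $i$, the fibers of $(\cX,\Delta,H)$ and $(\cZ_i,\Gamma_i,L_i)$ over $t$ are not isomorphic.
\item[(P5)] For every closed point $t\in T$, every element of $\Aut(X_t,\Delta_t,H_t)$ extends to an automorphism of $(\cX,\Delta)$ over $T$.
\end{enumerate}
Indeed, (P3) follows from Lemma~\ref{lem:field}. The scheme of isomorphisms between two families of polarized pairs is of finite type over the base. In (P4) its generic fiber is empty, so it is empty after shrinking $T_k$. In (P5) its generic fiber is finite by Lemma~\ref{lem:aut}, so it is a constant finite group scheme after shrinking $T_k$.

\emph{We do not shrink $T$ any further in this section.}

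\subsection{Models over a curve}
Fix an arbitrary closed point $t\in T$. Choose a morphism $(C,0)\to(T,t)$ from a pointed smooth curve whose image contains a very general closed point. Then the geometric generic point $\overline\xi$ of $C$ is very general. The pullback $(\cY,\Delta):=(\cX,\Delta)\times_TC$ is a Calabi--Yau family with $Y_0=X_t$. Its fibers are integral, so by (P2) it is $\QQ$-factorial and $\Cl(\cY)/\Pic(C)=\Lambda$.

\begin{defn}
A \emph{model} is a normal $\QQ$-factorial variety $\cY'$, projective over $C$, with a small map $\cY\dashrightarrow\cY'$ over $C$.
\end{defn}

With the strict transform $\Delta'$ of $\Delta$, a model is a Calabi--Yau family, because $(\cY',\Delta'+Y_0')$ is crepant to $(\cY,\Delta+Y_0)$. We identify divisors on different models by strict transform. By (P2), a finite base change does not change $\Lambda$, so it takes models to models.

A class $D\in N$ can be restricted to the special fiber of any model. We now compare these restrictions.

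\begin{lem}\label{lem:w}
Let $\cY'$ be a model. Then the induced map $\iota:(Y_0,\Delta_0)\dashrightarrow(Y_0',\Delta'_0)$ is a small modification, $Y_0'$ is $\QQ$-factorial, and
$$
w_{\cY'}:N\to\Cl(Y_0)\otimes\QQ=N,\qquad D\mapsto\iota^*\big(D|_{Y_0'}\big)
$$
is a linear automorphism.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:MM} and~\ref{lem:terminal}, $\iota$ is crepant and $\iota^{-1}$ contracts no divisor. So $\iota_*:\Cl(Y_0)\otimes\QQ\to\Cl(Y_0')\otimes\QQ$ is surjective, and it is injective only if $\iota$ is small.

On the other hand, the restriction $N\to\Pic(Y_0')\otimes\QQ$ is injective. Indeed, suppose that $D|_{Y_0'}\sim_{\QQ}0$, and let $A$ be ample on $\cY'$. For every $j\in\mathbb Z$, the divisor $A+jD$ is ample on $Y_0'$, hence on $Y'_{\overline\xi}$. So $D$ is numerically trivial on $Y'_{\overline\xi}$, which means that $D=0$ in $N$. Therefore
$$
\dim N\le\mathrm{rank}\Pic(Y'_0)\le\mathrm{rank}\Cl(Y'_0)\le\mathrm{rank}\Cl(Y_0)=\dim N,
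$$
and all the assertions follow from the equalities.
\end{proof}

Note that $w_\cY=\mathrm{id}$, and that $w_{\cY'}$ is not affected by finite base changes.

\begin{prop}\label{prop:rigid}
Let $\cY'$ be a model and let $\theta:(Y'_0,\Delta'_0)\to(Y_0,\Delta_0)$ be an isomorphism. After a finite base change, $\theta$ extends to an isomorphism $(\cY',\Delta')\to(\cY,\Delta)$ over $C$.
\end{prop}

\begin{proof}
Since $H^2(Y'_0,\cO)=0$, the scheme $\Pic_{\cY'/C}$ is smooth over $C$ along the fiber over $0$. So $\theta^*H_t$ extends to a line bundle $L'$ on $\cY'$ after an \'etale base change. As $\theta^*H_t$ is very ample and has no higher cohomology, $L'$ is relatively very ample near $0$. Intersection numbers on the fibers are constant, so (P3) applies to $(Y'_{\overline\xi},\Delta'_{\overline\xi},L'_{\overline\xi})$.

Hence, after a finite base change, the generic fiber of $(\cY',\Delta',L')$ is isomorphic to that of $(\cY,\Delta,H)$ or to that of some $(\cZ_i,\Gamma_i,L_i)\times_TC$. By Lemma~\ref{lem:MM}~(2), this isomorphism extends over $0$. The second case is then excluded by (P4). So there is an isomorphism $\psi:(\cY',\Delta',L')\to(\cY,\Delta,H)$. By (P5), the element $\theta\circ\psi_0^{-1}$ of $\Aut(X_t,\Delta_t,H_t)$ extends to an automorphism $\alpha$ of $(\cY,\Delta)$, and $\alpha\circ\psi$ extends $\theta$.
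\end{proof}

The next lemma uses the familiar technique of restricting a relative MMP to a fiber (cf.\ \cite{dFH11,HMX18}).

\begin{lem}\label{lem:mmp}
Let $\cY'$ be a model, and let $D\in N$ be such that $w_{\cY'}(D)$ is big and movable on $Y_0$. Then there is a model $\cY''$ with $w_{\cY''}=w_{\cY'}$ on which $D$ is big and semi-ample over $C$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:w}, $D|_{Y'_0}$ is big and movable. Suppose first that $D$ is big over $C$, and run a $D$-MMP on $\cY'$. Let $h$ be the first contraction. The set $\Exc(h)\cap Y'_0$ is covered by curves on which $D$ is negative. So it lies in the stable base locus of $D|_{Y_0'}$ and has codimension at least two in $Y'_0$. A horizontal divisor meets $Y_0'$ in codimension one, and an irreducible fiber cannot be contracted. Hence $h$ is small, and its flip is a model $\cY^+$.

The flip is an open immersion on $\cY'\setminus\Exc(h)$. This open set contains the generic points of all prime divisors of $Y_0'$, and by Lemma~\ref{lem:w} their images are the generic points of all prime divisors of $Y_0^+$. Therefore $w_{\cY^+}=w_{\cY'}$, and we can repeat the argument. The MMP ends with the required model $\cY''$. Computing the top self-intersection of $D$ on its fibers, we also get
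\begin{equation}\label{eq:vol}
\vol(Y_{\overline\xi},D)=\vol(Y_0,w_{\cY'}(D)).
\end{equation}

It remains to show that $D$ is big over $C$. Let $A$ be ample on $\cY'$. For rational $s\ge0$, the class $w_{\cY'}(D+sA)$ is big and movable. Whenever $D+sA$ is big over $C$, formula \eqref{eq:vol} gives
$$
\vol(Y_{\overline\xi},D+sA)\ge\vol(Y_0,w_{\cY'}(D))>0.
$$
The left-hand side is continuous in $s$ and positive for $s\gg0$, so it is positive at $s=0$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\cY'$ be a model and let $\gamma\in\PsAut(Y_0,\Delta_0)$. After a finite base change, there is a small self-map $g$ of $(\cY,\Delta)$ over $C$ such that
$$
g_0=\gamma\quad\text{and}\quad w_{\cY'}\circ g^*=\gamma^*\ \text{ on }N.
$$
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:mmp} to $D:=w_{\cY'}^{-1}(\gamma^*H_t)$. We get a model $\varphi:\cY\dashrightarrow\cY''$ with $w_{\cY''}=w_{\cY'}$ on which $D$ is semi-ample. The map $\theta:=\gamma\circ\varphi_0^{-1}:Y''_0\dashrightarrow Y_0$ is small, and $\theta^*H_t\sim_{\QQ}D|_{Y''_0}$ is semi-ample. So $\theta$ is a morphism, and it is an isomorphism because $Y_0$ is $\QQ$-factorial. By Proposition~\ref{prop:rigid}, it extends to an isomorphism $\psi:\cY''\to\cY$.

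Put $g:=\psi\circ\varphi$. Then $g_0=\gamma$. For $B\in N$, the transform of $g^*B$ on $\cY''$ is $\psi^*B$, so
$$
w_{\cY''}(g^*B)=\varphi_0^*\theta^*(B|_{Y_0})=\gamma^*B.\qedhere
$$
\end{proof}

The following proposition is the heart of the paper.

\begin{prop}\label{prop:key}
For every model $\cY'$, the map $\cY\dashrightarrow\cY'$ is an open immersion near the generic point of every prime divisor of $Y_0$. In particular, $\iota^*(D|_{Y_0'})\sim D|_{Y_0}$ for all $D\in\Lambda$, and $w_{\cY'}=\mathrm{id}$.
\end{prop}

\begin{proof}
Run an MMP on $\cY$ for the transform of an ample divisor on $\cY'$. This divisor is movable, so only flips occur. The output has a small morphism to the $\QQ$-factorial variety $\cY'$, so it equals $\cY'$. By induction, it suffices to consider one flip
$$
\cY^1\xrightarrow{\ h\ }\overline\cY\longleftarrow\cY^2,
$$
and to prove the assertion for $\cY^2$ assuming it for $\cY^1$. Put $w:=w_{\cY^2}$.

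\setcounter{step}{0}
\begin{step}
In this step, we find a big class fixed by $w$. Let $P\in\Lambda$ be the pullback of an ample Cartier divisor on $\overline\cY$. Its restrictions to $Y_0^1$ and $Y_0^2$ are pullbacks of the same Cartier divisor on $\overline Y_0$. The map $Y_0^1\dashrightarrow Y_0^2$ is small by Lemma~\ref{lem:w}, so these restrictions are strict transforms of each other. Hence $w(P)=w_{\cY^1}(P)=P$.
\end{step}

\begin{step}
In this step, we show that $w=\mathrm{id}$. Apply Lemma~\ref{lem:lift} to $\cY^2$ and $\gamma=\mathrm{id}$. After a finite base change, we get $g$ with $g_0=\mathrm{id}$ and $g^*=w^{-1}$ on $N$. By Step~1, $g^*$ fixes a positive multiple of $P$ in $\Lambda$. Thus $g$ induces an automorphism of the geometric generic fiber of $\overline\cY$, which is the $\mathrm{Proj}$ of the section ring of $P$. This automorphism preserves the boundary and an ample line bundle, so it has finite order by Lemma~\ref{lem:aut}. Lemma~\ref{lem:tame} gives $g=\mathrm{id}$, and so $w=\mathrm{id}$.
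\end{step}

\begin{step}
In this step, we finish the proof. Let $A$ be ample on $\cY^2$. Then $w_{\cY^1}(A)=A=w(A)$ is movable on $Y_0$, so $A|_{Y_0^1}$ is movable. But $A$ is negative on every curve contracted by $h$. Hence $\Exc(h)\cap Y_0^1$ has codimension at least two in $Y_0^1$. Since the flip is an open immersion outside $\Exc(h)$, the assertion holds for $\cY^2$.\qedhere
\end{step}
\end{proof}

\section{Generic constancy}\label{section:main}

\subsection{Main theorems}

\begin{thm}\label{thm:main}
Let $f:\cX\to T$ be a surjective projective morphism of normal complex varieties, and let $\Delta$ be a boundary on $\cX$. Suppose that $(X_\gen,\Delta_\gen)$ is a $\QQ$-factorial strict Calabi--Yau pair. After shrinking $T$, the following hold for every closed point $t\in T$. The fiber $(X_t,\Delta_t)$ is a $\QQ$-factorial strict Calabi--Yau pair, restriction of divisors on $\cX$ identifies $\Cl(X_\gen)$ with $\Cl(X_t)$, and under this identification:
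\begin{enumerate}[$(1)$]
\item $h^0(X_\gen,D)=h^0(X_t,D)$ for every big $D\in\Cl(X_\gen)$, and the volume functions agree.
\item $X_\gen$ and $X_t$ have the same big movable $\QQ$-divisor classes. Moreover, $\Eff(X_\gen)=\Eff(X_t)$ and $\Mov(X_\gen)=\Mov(X_t)$.
\item There is an isomorphism $\PsAut(X_\gen,\Delta_\gen)\cong\PsAut(X_t,\Delta_t)$ compatible with the actions on the class groups.
\end{enumerate}
\end{thm}

An \'etale morphism has open image, so this implies Theorem~\ref{thm:main-intro}.

\begin{proof}
We may assume that $\dim T>0$. In Steps~1--3 we suppose that $(X_\gen,\Delta_\gen)$ is terminal, and we use the notation of Section~\ref{section:models}. Since $\overline\xi$ is very general, it suffices to compare $Y_{\overline\xi}$ with $Y_0=X_t$.

\setcounter{step}{0}
\begin{step}
In this step, we prove (1). Let $D\in\Lambda$ be big on $Y_{\overline\xi}$, and let $\cY\dashrightarrow\cZ$ be the outcome of a $D$-MMP. The contracted divisors are horizontal, and $(\cZ,\Delta_\cZ)$ is a Calabi--Yau family crepant to $(\cY,\Delta)$. Extracting the contracted divisors, we get a model $\cY'$ with a morphism $\pi:\cY'\to\cZ$, and
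$$
D=\pi^*D_\cZ+E
$$
with $E$ effective and $\pi$-exceptional. The image of each component of $E$ has dimension at most $n-1$ and dominates $C$, so it meets $Z_0$ in dimension at most $n-2$. Thus $E|_{Y_0'}$ is exceptional over $Z_0$. By Proposition~\ref{prop:key},
$$
h^0(Y_0,D|_{Y_0})=h^0(Y'_0,D|_{Y'_0})=h^0(Z_0,D_\cZ|_{Z_0}).
$$
Also, $h^0(Y_{\overline\xi},D)=h^0(Z_{\overline\xi},D_\cZ)$. The sheaf $\cO_\cZ(D_\cZ)$ is flat over $C$. It is Cohen--Macaulay by \cite[Corollary~5.25]{KM98}, so it restricts to $\cO_{Z_0}(D_\cZ|_{Z_0})$. Since $D_\cZ$ is nef and big on both fibers, Kawamata--Viehweg vanishing shows that both numbers are Euler characteristics. Hence they are equal.

Applying this to multiples, we see that the two volume functions agree on the big cone of $Y_{\overline\xi}$, and by continuity on its closure. Suppose that a class is big on $Y_0$ but not on $Y_{\overline\xi}$. The segment joining it to $H$ meets the boundary of the big cone of $Y_{\overline\xi}$. At that point one volume is zero and the other is positive, a contradiction. So the big cones coincide, and so do the volume functions and the pseudo-effective cones.
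\end{step}

\begin{step}
In this step, we complete the proof of (2). If $D\in N$ is big and movable on $Y_0$, then it is semi-ample on some model by Lemma~\ref{lem:mmp}, so it is movable on $Y_{\overline\xi}$. Conversely, let $D$ be big and movable on $Y_{\overline\xi}$. The fibers are integral, so $D$ is movable over $C$. A $D$-MMP therefore consists of flips and ends with a model $\cY'$ on which $D$ is semi-ample. Then $w_{\cY'}(D)$ is movable on $Y_0$, and it equals $D$ by Proposition~\ref{prop:key}. Finally, big movable rational classes are dense in the movable cone.
\end{step}

\begin{step}
In this step, we prove (3). Fix an extension to $\overline{\CC(C)}$ of the valuation at $0$. An element $g\in\PsAut(Y_{\overline\xi},\Delta_{\overline\xi})$ is defined after a finite base change, where the base point is determined by this valuation. By Lemma~\ref{lem:MM}, it is a small self-map of $\cY$, and so it makes $\cY$ into a model. By Lemma~\ref{lem:w} and Proposition~\ref{prop:key}, we have $g_0\in\PsAut(Y_0,\Delta_0)$ and $g_0^*=g^*$ on $\Lambda$.

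The homomorphism $g\mapsto g_0$ is surjective by Lemma~\ref{lem:lift} with $\cY'=\cY$. If $g_0=\mathrm{id}$, then $g^*H=H$. So $g$ has finite order by Lemma~\ref{lem:aut}, and $g=\mathrm{id}$ by Lemma~\ref{lem:tame}.
\end{step}

\begin{step}
In this step, we treat the klt case. Take a $\QQ$-factorial terminalization of $(X_\gen,\Delta_\gen)$ and spread it out to $\pi:(\widetilde\cX,\widetilde\Delta)\to(\cX,\Delta)$. Shrink $T$ so that the theorem holds for $\widetilde\cX$, the exceptional divisors $E_1,\dots,E_l$ of $\pi$ restrict to those of each fiber, and generators of $\Cl(X_\gen)$ are $\QQ$-Cartier on $\cX$. Then $\Cl(X_t)=\Cl(\widetilde X_t)/\langle E_1,\dots,E_l\rangle$ is identified with $\Cl(X_\gen)$, and $X_t$ is $\QQ$-factorial.

On each fiber, the big (resp.\ big and movable) classes on $X_t$ are the images under $\pi_*$ of those on $\widetilde X_t$. For a Weil divisor $D$ on $\cX$, the divisor $\lceil\pi^*D\rceil-\pi^*D$ is effective and exceptional, so $h^0(X_t,D)=h^0(\widetilde X_t,\lceil\pi^*D\rceil)$. By Lemma~\ref{lem:terminal}, $\PsAut(X_t,\Delta_t)$ is the subgroup of $\PsAut(\widetilde X_t,\widetilde\Delta_t)$ that permutes the $E_j$. This can be read off from the action on the class group, since each $E_j$ is the only effective divisor in its class. The same descriptions hold over $\gen$, so (1)--(3) follow.\qedhere
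\end{step}
\end{proof}

\begin{thm}\label{thm:threefold}
In Theorem~\ref{thm:main}, suppose that $\dim X_\gen=3$, $\Delta=0$ and $K_{X_\gen}\sim0$. After shrinking $T$, we have $\Nef(X_\gen)=\Nef(X_t)$ and $\Aut(X_\gen)\cong\Aut(X_t)$ for every closed point $t\in T$.
\end{thm}

\begin{proof}
The automorphism group is the stabilizer of the nef cone in $\PsAut$, so it is enough to treat the cones. A divisor is nef if and only if its pullback to a terminalization is nef. Hence we may use the setting of Section~\ref{section:models}, with $K_\cX\sim0$. Openness of ampleness gives $\Nef(Y_0)\subseteq\Nef(Y_{\overline\xi})$.

Suppose that a Cartier divisor $D$ is ample on $Y_{\overline\xi}$ but not nef on $Y_0$. We may assume that it is ample over $C\setminus\{0\}$. Let $h:\cY\to\overline\cY$ be the contraction of a $D$-negative extremal ray. Then $\Exc(h)\subseteq Y_0$. By Theorem~\ref{thm:main}~(2), $D|_{Y_0}$ is movable, so $\dim\Exc(h)=1$ and $h(\Exc(h))$ is finite.

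Since $\overline\cY$ is a Calabi--Yau family, $\overline Y_0$ is normal. It is a small modification of $Y_0$, so it is a terminal threefold with trivial canonical divisor. Its singularities are therefore hypersurface singularities \cite[Corollary~5.38]{KM98}, and the fourfold $\overline\cY$ is a local complete intersection along $\overline Y_0$. A complete intersection local ring of dimension at least four is parafactorial \cite[XI, Th\'eor\`eme~3.13]{SGA2}. As $h_*D$ is Cartier outside finitely many points, it is Cartier. Then $D=h^*h_*D$ is trivial on the contracted curves, a contradiction.
\end{proof}

\subsection{Applications}

\begin{cor}\label{cor:finite}
Let $(\cX,\Delta)\to T$ be a flat projective family over a variety whose closed fibers are $\QQ$-factorial strict Calabi--Yau pairs. Then $T$ has a finite partition into locally closed subsets such that, on each of them, the group $\Cl(X_t)$, the volume function, the cones $\Eff(X_t)$ and $\Mov(X_t)$, and the group $\PsAut(X_t,\Delta_t)$ with its action on $\Cl(X_t)$ are constant up to isomorphism.
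\end{cor}

\begin{proof}
The geometric generic fiber over any subvariety of $T$ is isomorphic, as an abstract pair, to a very general closed fiber over that subvariety. So it satisfies the assumptions of Theorem~\ref{thm:main}, and we conclude by Noetherian induction.
\end{proof}

Let $\mathrm{Mov}^+(X)$ be the convex hull of the rational points of $\Mov(X)$. By the \emph{movable cone conjecture} for a $\QQ$-factorial Calabi--Yau pair $(X,\Delta)$, we mean the statement that the image of $\PsAut(X,\Delta)$ in $\mathrm{GL}(N^1(X))$ acts on $\mathrm{Mov}^+(X)$ with a rational polyhedral fundamental domain. This is Morrison's formulation \cite{Mor96}; see \cite{Tot10} for pairs and for Kawamata's variant.

\begin{cor}\label{cor:Qbar}
Fix $n$. If the movable cone conjecture holds for all $n$-dimensional $\QQ$-factorial strict Calabi--Yau pairs defined over $\overline{\QQ}$, then it holds for all such pairs over $\CC$. The same is true within the class of smooth varieties with $\Delta=0$.
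\end{cor}

\begin{proof}
A given pair $(X,\Delta)$ is a base change of the geometric generic fiber of a family over a variety $T$ defined over $\overline{\QQ}$. The family can be taken smooth if $X$ is smooth. By Theorem~\ref{thm:main} and Lemma~\ref{lem:field}, every closed fiber over some dense open subset of $T_\CC$ has the same class group, movable cone and group action as $(X,\Delta)$. This open subset contains a point of $T(\overline{\QQ})$.
\end{proof}

\section{Examples}\label{section:examples}

The examples in this section concern the hypotheses of Theorem~\ref{thm:main}.

\begin{eg}\label{eg:F2}
This example shows that it is necessary to shrink $T$. Let $\cX$ be the small resolution of
$$
\{xy=z^2-t^2u^2\}\subset\mathbb P^3\times\mathbb A^1
$$
obtained by blowing up $\{x=z-tu=0\}$. Let $\Delta$ be one half of the pullback of a general quartic surface. Near $t=0$ the fibers are smooth strict Calabi--Yau pairs. We have $X_t\cong\mathbb P^1\times\mathbb P^1$ for $t\ne0$, while $X_0$ is the Hirzebruch surface $\mathbb F_2$. The class of its $(-2)$-curve is the difference of the two rulings, which is not pseudo-effective on $X_t$ for $t\neq0$. The flop of this curve is a model for which the map $w$ of Lemma~\ref{lem:w} exchanges the two rulings.
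\end{eg}

\begin{eg}\label{eg:lc}
This example shows that the theorem fails for log canonical pairs. Fix very general points $p_1,\dots,p_8$ on a smooth plane cubic $B$. For $t\in B$ different from these points, let $X_t$ be the blow-up of $\mathbb P^2$ at $p_1,\dots,p_8,t$, with exceptional curves $E_1,\dots,E_9$. Let $B$ also denote the strict transform. Then $(X_t,B)$ is log canonical and $K_{X_t}+B\sim0$. For $m\ge2$, put
$$
\alpha_m:=mB+E_9-E_1,
$$
so that $\alpha_m^2=-2$ and $\alpha_m\cdot B=0$. If $t$ is very general, then $X_t$ has no $(-2)$-curves. Since $B$ is nef, the Zariski decomposition shows that a pseudo-effective class orthogonal to $B$ is nef. So $\alpha_m$ is not pseudo-effective.

On the other hand, $\alpha_m|_B$ is trivial for $(m-1)^2$ values of $t$. For these values $\alpha_m$ is effective. Indeed, $\chi(\alpha_m)=0$ and $h^2(\alpha_m)=h^2(\alpha_m-B)=0$, so
$$
h^0(\alpha_m)=h^1(\alpha_m)\ge h^1(B,\cO_B)=1.
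$$
Hence the pseudo-effective cone jumps at infinitely many points of $B$.
\end{eg}

\begin{eg}\label{eg:K3}
This example shows that the vanishing of $H^2(\cO)$ cannot simply be omitted. In a non-isotrivial family of projective K3 surfaces, the Picard number jumps on a dense subset of the base \cite{Ogu03}. So even the class group is not generically constant.
\end{eg}

\begin{thebibliography}{BCHM10}

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem[Amb05]{Amb05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem[BFMT25]{BFMT25} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, preprint (2025).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

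\bibitem[CDK95]{CDK95} E.~Cattani, P.~Deligne and A.~Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

\bibitem[CLLZ25]{CLLZ25} S.~R.~Choi, X.~Li, Z.~Li and C.~Zhou, \emph{On the Morrison--Kawamata dream space and its applications}, preprint (2025).

\bibitem[CLZ25]{CLZ25} S.~R.~Choi, Z.~Li and C.~Zhou, \emph{Variation of cones of divisors in a family of varieties -- Fano type case}, preprint (2025).

\bibitem[dFH11]{dFH11} T.~de Fernex and C.~D.~Hacon, \emph{Deformations of canonical pairs and Fano varieties}, J. Reine Angew. Math. \textbf{651} (2011), 97--126.

\bibitem[Gro97]{Gro97} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997), 187--220.

\bibitem[HMX18]{HMX18} C.~D.~Hacon, J.~McKernan and C.~Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018), 865--901.

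\bibitem[Kle05]{Kle05} S.~L.~Kleiman, \emph{The Picard scheme}, in Fundamental algebraic geometry, Math. Surveys Monogr. \textbf{123}, Amer. Math. Soc., 2005.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.

\bibitem[Les14]{Les14} J.~Lesieutre, \emph{The diminished base locus is not always closed}, Compos. Math. \textbf{150} (2014), 1729--1741.

\bibitem[Lut24]{Lut24} W.~Lutz, \emph{The Morrison cone conjecture under deformation}, preprint (2024).

\bibitem[Mar10]{Mar10} E.~Markman, \emph{Modular Galois covers associated to symplectic resolutions of singularities}, J. Reine Angew. Math. \textbf{644} (2010), 189--220.

\bibitem[MM64]{MM64} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

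\bibitem[Mor96]{Mor96} D.~R.~Morrison, \emph{Beyond the K\"ahler cone}, in Proceedings of the Hirzebruch 65 Conference on Algebraic Geometry, Israel Math. Conf. Proc. \textbf{9} (1996), 361--376.

\bibitem[Ogu03]{Ogu03} K.~Oguiso, \emph{Local families of K3 surfaces and applications}, J. Algebraic Geom. \textbf{12} (2003), 405--433.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Sze99]{Sze99} B.~Szendr\H{o}i, \emph{Some finiteness results for Calabi--Yau threefolds}, J. London Math. Soc. (2) \textbf{60} (1999), 689--699.

\bibitem[Tot10]{Tot10} B.~Totaro, \emph{The cone conjecture for Calabi--Yau pairs in dimension 2}, Duke Math. J. \textbf{154} (2010), 241--263.

\bibitem[Wil92]{Wil92} P.~M.~H.~Wilson, \emph{The K\"ahler cone on Calabi--Yau threefolds}, Invent. Math. \textbf{107} (1992), 561--583; erratum, \textbf{114} (1993), 231--233.

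\end{thebibliography}

\end{document}
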